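\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\can}{\mathcal{K}}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\cone}{\mathcal{C}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\area}{area}

\begin{document}
\title[Conjugacy rigidity]{Conjugacy rigidity for surfaces without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed surface of genus at least 2 without conjugate points is determined up to isometry by the smooth conjugacy class of its geodesic flow, and up to homothety by its smooth orbit foliation. Nothing is assumed about the curvature, about hyperbolicity of the flow, or about the competing metric.
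\end{abstract}

\section{Introduction}

\subsection{Main results}

Let $(M,g)$ be a closed surface of genus at least $2$ without conjugate points. The geodesic flow $\phi^t$ on the unit tangent bundle $SM$ need not be Anosov. Nevertheless, Climenhaga, Knieper, and War showed that it has a unique measure of maximal entropy \cite{CKW21} and that its closed geodesics obey Margulis's counting law \cite{CKW22}. The inverse question, whether the flow determines the metric, is the \emph{conjugacy rigidity problem}. It has been solved for surfaces of nonpositive curvature and for Anosov surfaces. We solve it for smooth conjugacies without either assumption. Throughout, all metrics are smooth, and smooth means $C^\infty$.

\begin{theorem}\label{thm:conj}
Let $(M_1,g_1)$ be a closed connected surface of negative Euler characteristic without conjugate points, and let $(M_2,g_2)$ be any closed connected surface. If $\Phi\colon SM_1\to SM_2$ is a smooth diffeomorphism with $\Phi\circ\phi_1^t=\phi_2^t\circ\Phi$ for all $t$, then there are an isometry $F\colon M_1\to M_2$ and $t_0\in\R$ such that
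\[
\Phi=\phi_2^{t_0}\circ dF .
\]
\end{theorem}

Earlier work is reviewed in \S\ref{sec:history}, and the proof is sketched in \S\ref{sec:outline}. The time parametrization turns out to be unnecessary. By a \emph{smooth orbit equivalence} we mean a smooth diffeomorphism that carries oriented orbits to oriented orbits.

\begin{theorem}\label{thm:orbit}
Let $M_1,M_2$ be as in Theorem \ref{thm:conj}, and let $\Phi\colon SM_1\to SM_2$ be a smooth orbit equivalence of the geodesic flows. Then there are $c>0$, a diffeomorphism $F\colon M_1\to M_2$ with $F^*g_2=c^2g_1$, and $\tau\in C^\infty(SM_1)$ such that
\[
\Phi(v)=\phi_2^{\tau(v)}\big(c^{-1}dF(v)\big)\quad\text{for all }v\in SM_1 .
\]
\end{theorem}

\begin{corollary}\label{cor:symp}
Let $M_1,M_2$ be as in Theorem \ref{thm:conj}. If their closed unit cotangent disk bundles are symplectomorphic as manifolds with boundary, then $M_1$ and $M_2$ are isometric.
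\end{corollary}

The hypothesis on conjugate points cannot be dropped, since Croke and Kleiner \cite{CK94} found non-isometric metrics with smoothly conjugate flows on every surface. Flat tori show that Theorem \ref{thm:orbit} needs the hypothesis on the Euler characteristic.

The main step is a construction of invariant distributions. Write $X$ for the generator of the flow, and $w=\sum_k w_k$ for the Fourier expansion of a distribution along the fibers of $SM$; see \S\ref{sec:fourier}. A holomorphic $m$-differential $q$ is identified with the function $v\mapsto q(v,\dots,v)$, which lies in the $m$th mode.

\begin{theorem}\label{thm:inv}
Let $(M,g)$ be a closed connected oriented surface of genus at least $2$ without conjugate points. For every $m\ge1$ and every holomorphic $m$-differential $q$, there is a distribution $w$ on $SM$ with
\[
Xw=0,\qquad w_m=q,\qquad w_k=0\text{ for all }k<m .
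\]
\end{theorem}

This also gives the infinitesimal counterpart of Theorem \ref{thm:conj}, for tensors of every order.

\begin{theorem}\label{thm:tomo}
Let $(M,g)$ be as in Theorem \ref{thm:inv}, let $m\geq1$, and let $u\in C^\infty(SM)$. If $(Xu)_k=0$ for all $|k|>m$, then $u_k=0$ for all $|k|\ge m$. In particular, a symmetric $m$-tensor that is a smooth coboundary for the geodesic flow is the symmetrized covariant derivative of a symmetric $(m-1)$-tensor.
\end{theorem}

\begin{remark}\label{rmk:difficulty}
For Anosov surfaces, Theorem \ref{thm:conj} is due to Guillarmou, Lefeuvre, and Paternain \cite{GLP25}. Their argument uses hyperbolicity in two essential places. First, the required invariant distributions come from a strict form of the index inequality. Without conjugate points one only knows that the index form is nonnegative, and the resulting estimate degenerates exactly in the degree of one-forms, which is the degree that is needed. Second, the singularities of these distributions are confined to a cone bounded by the stable and unstable bundles. In our setting those bundles may coincide and may be discontinuous \cite{BBB87}. This is the same obstacle that \cite[Remark 1.5]{CKW22} identifies for the counting problem. In \S\ref{sec:outline} we explain how both difficulties are avoided.
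\end{remark}

\begin{remark}\label{rmk:short}
We do not prove that the lengths of the closed geodesics alone determine the metric. The proof uses the smoothness of $\Phi$, and outside the Anosov class we do not know that equal marked length spectra produce a smooth orbit equivalence. Theorem \ref{thm:orbit} reduces the marked length spectrum problem for surfaces without conjugate points to this question of regularity.
\end{remark}

\subsection{History}\label{sec:history}

We mention only the work closest to ours; Croke's survey \cite{Cr04} gives a wider account.

\subsubsection{Types of rigidity}

Within a class of metrics without conjugate points, one can try to recover the metric from three successively weaker kinds of data:
\begin{itemize}
\item the geodesic flow up to \emph{smooth conjugacy};
\item the geodesic flow up to \emph{continuous conjugacy};
\item the \emph{marked length spectrum}, which assigns to each free homotopy class the length of its closed geodesics.
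\end{itemize}
The last problem was posed for negative curvature by Burns and Katok \cite{BK85}. For Anosov surfaces the three kinds of data are equivalent; see \cite{GLP25}.

\subsubsection{Negative and nonpositive curvature}

Guillemin and Kazhdan \cite{GK80} introduced Fourier analysis along the fibers and proved infinitesimal rigidity in negative curvature. Katok \cite{Ka88} proved rigidity within a conformal class. Otal \cite{Ot90} and Croke \cite{Cr90} showed that the marked length spectrum determines a negatively curved surface. Croke's paper also proves conjugacy rigidity in nonpositive curvature, and Croke, Fathi, and Feldman \cite{CFF92} obtained the corresponding statement for the marked length spectrum. All of these results, except Katok's, depend on the sign of the curvature.

\subsubsection{Beyond nonpositive curvature}

For Anosov surfaces, Theorem \ref{thm:tomo} was proved by Dairbekov and Sharafutdinov \cite{DS03} for $m=1$, by Paternain, Salo, and Uhlmann \cite{PSU14} for $m=2$, and by Guillarmou \cite{Gu17} for all $m$. The paper \cite{PSU14} constructs invariant distributions by duality from the Pestov identity, and \cite{Gu17} shows how to multiply them. Bohr, Lefeuvre, and Paternain \cite{BLP24} proved that such products make sense on every closed oriented surface. Guillarmou, Lefeuvre, and Paternain \cite{GLP25} used invariant distributions to prove marked length spectrum rigidity for Anosov surfaces, building on the solution by Pestov and Uhlmann \cite{PU05} of the boundary rigidity problem for simple surfaces. More recently, fiberwise Fourier analysis has been applied to the ergodicity problem in nonpositive curvature \cite{Le26,RRW26}.

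To our knowledge, Theorem \ref{thm:conj} was previously open even for surfaces without focal points.

\subsection{Outline of the proof}\label{sec:outline}

The proof of Theorem \ref{thm:orbit} has the following steps.
\begin{enumerate}[itemsep=1ex]
\item \emph{Half-differentials (\S\ref{sec:half}):} dividing the zeros of a holomorphic one-form into two equal groups writes it as a product of two holomorphic sections of line bundles. Each factor can be treated as a Fourier mode of degree $\frac12$.
\item \emph{Energy inequality (\S\ref{sec:energy}):} absence of conjugate points gives $\sum_k(k^2-1)\|(Xu)_k\|^2\ge0$, for half-integer as well as integer modes. This gives no control of the mode $k=1$, but it does control the mode $k=\frac12$.
\item \emph{Invariant distributions (\S\ref{sec:inv}):} by duality each factor extends to an invariant distribution. Multiplying the extensions proves Theorem \ref{thm:inv}.
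\item \emph{Positive Jacobi fields (\S\S\ref{sec:jacobi} and \ref{sec:cones}):} the singularities of these distributions lie in the cone of positive Jacobi fields. The edges of this cone are characterized by the divergence of an integral, so a smooth conjugacy preserves it.
\item \emph{Periods (\S\ref{sec:periods}):} transporting the distributions by the conjugacy shows that the two surfaces, and all their finite covers, have the same period matrices.
\item \emph{From periods to the metric (\S\ref{sec:completion}):} Torelli's theorem gives a conformal map in the correct homotopy class, and Katok's argument shows that it is a homothety.
\end{enumerate}

Steps (5) and (6) follow \cite{GLP25}. The duality and multiplication arguments in step (3) come from \cite{PSU14,Gu17,BLP24}. What is new is the passage to half-integer degrees in steps (1)--(3), and the use in step (4) of a description of the cone that needs no hyperbolicity.

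\section{Definitions and geometric preliminaries}\label{sec:prelim}

\subsection{Geodesic flows and standing assumptions}

Until the last part of \S\ref{sec:isometry}, all surfaces are closed, connected, oriented, and of genus at least $2$. We regard them as Riemann surfaces, with complex structure $J$. Let $\pi\colon SM\to M$ be the projection and $K$ the Gaussian curvature. Let $V$ generate the positive rotation of the fibers, and put $H=[V,X]$. Then $X$ and $H$ are the horizontal lifts of $v$ and $Jv$, and
\begin{equation}\label{eqn:comm}
[V,X]=H,\qquad [V,H]=-X,\qquad [X,H]=KV .
\end{equation}
The contact form $\alpha$ is defined by $\alpha(X)=1$ and $\alpha(H)=\alpha(V)=0$, and $X$ is its Reeb field. The Liouville measure $\mu=|\alpha\wedge d\alpha|$ has mass $2\pi\area(M)$ and is preserved by $X$, $H$, and $V$. We use it to define $L^2$ norms and to identify functions with distributions.

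\subsection{Closed geodesics and expansive vectors}

Suppose that $M$ has no conjugate points. Then every geodesic in the universal cover $\widetilde M$ minimizes length. Every nontrivial free homotopy class in $M$ contains a closed geodesic, and all closed geodesics in one class have the same length \cite[\S2.1]{CKW22}. A vector is \emph{expansive} if the only geodesics in $\widetilde M$ that stay at bounded distance from a lift of its geodesic, for all positive and negative times, are the time shifts of that lift.

\begin{theorem}[{\cite{CKW21}}]\label{thm:CKW}
If $M$ has no conjugate points, then its geodesic flow has a unique measure of maximal entropy. This measure is ergodic and fully supported, and almost every vector is expansive.
\end{theorem}

We use only the consequence that some expansive vector has a dense orbit. In particular, continuous invariant functions are constant.

\subsection{Jacobi fields}\label{sec:jacobi}

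For $v\in SM$ put $\Jac_v=\{\sigma\in T_v^*SM:\sigma(X)=0\}$. Given $\sigma\in\Jac_v$, let $\sigma_t=(\phi^{-t})^*\sigma\in\Jac_{\phi^tv}$ and $j_\sigma(t)=\sigma_t(V)$. We have $\frac d{dt}\sigma_t(Y)=\sigma_t([X,Y])$ for every vector field $Y$, so \eqref{eqn:comm} gives
\begin{equation}\label{eqn:jacobi}
j_\sigma'=-\sigma_t(H),\qquad j_\sigma''+K(\pi\phi^tv)\,j_\sigma=0 .
\end{equation}
Thus $\Jac_v$ is the space of solutions of the Jacobi equation. We give it the norm for which $|\sigma_t|^2=j_\sigma(t)^2+j_\sigma'(t)^2$. Since $d\alpha(H,V)=-1$, the Wronskian $W(\sigma,\rho)=j_\sigma j_\rho'-j_\sigma'j_\rho$ satisfies
\begin{equation}\label{eqn:wronskian}
\sigma\wedge\rho=-W(\sigma,\rho)\,d\alpha .
\end{equation}

\begin{definition}\label{def:cone}
The \emph{positive cone} $\cone^+$ is the set of nonzero $\sigma\in T^*SM$ such that $\sigma(X)=0$ and $j_\sigma(t)\ge0$ for all $t\in\R$. We put $\cone^-=-\cone^+$.
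\end{definition}

These cones are closed in $T^*SM\setminus0$, and reversing the orientation of $M$ interchanges them. A nonzero solution of \eqref{eqn:jacobi} changes sign at each of its zeros. Therefore
\begin{equation}\label{eqn:strict}
\sigma(V)>0\quad\text{for every }\sigma\in\cone^+ .
\end{equation}
The next lemma is classical in substance: the lines $G^\pm_v$ are the Green bundles \cite{Gr58}, described here as principal solutions. It is proved in Appendix \ref{sec:appendix}.

\begin{lemma}\label{lem:green}
Suppose that $M$ has no conjugate points, and let $v\in SM$.
\begin{enumerate}
\item The nonzero $\sigma\in\Jac_v$ with $\int_0^\infty|\sigma_t|^{-2}\,dt=\infty$ form, together with $0$, a line $G_v^+$. Those with $\int_{-\infty}^0|\sigma_t|^{-2}\,dt=\infty$ form a line $G_v^-$ in the same way.
\item The fiber $\cone_v^+$ is nonempty and convex, and
\[
\cone_v^+\cup\cone_v^-=\{\sigma+\rho:\sigma\in G_v^+,\ \rho\in G_v^-,\ W(\sigma,\rho)\ge0\}\setminus\{0\}.
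\]
\end{enumerate}
\end{lemma}

The lemma allows $G_v^+=G_v^-$, and it makes no claim of continuity in $v$.

\subsection{Fourier modes}\label{sec:fourier}

For $k\in\Z$, let $\Omega_k$ be the space of smooth functions on $SM$ with $Vu=iku$. Expanding along the fibers writes every smooth function or distribution as $u=\sum_ku_k$, with $Vu_k=iku_k$. The operators $\eta_\pm=\frac12(X\mp iH)$ of \cite{GK80} map $\Omega_k$ to $\Omega_{k\pm1}$ and satisfy $\eta_+^*=-\eta_-$. Since $X=\eta_++\eta_-$, we have
\begin{equation}\label{eqn:modes}
(Xu)_k=\eta_+u_{k-1}+\eta_-u_{k+1}.
\end{equation}

Let $\can$ be the canonical bundle of $M$. For $m\geq 0$, evaluation on $(v,\dots,v)$ identifies the sections of $\can^m$ with $\Omega_m$. Under this identification $\eta_\pm$ are elliptic operators on $M$, and the kernel of $\eta_-$ consists of the holomorphic $m$-differentials. For a holomorphic one-form $a$ and any complex one-form $\beta$, integration over the fibers gives
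\begin{equation}\label{eqn:pairing}
\int_{SM}a(v)\beta(v)\,d\mu=i\pi\int_Ma\wedge\beta .
\end{equation}

\section{Half-differentials and the energy inequality}\label{sec:half-energy}

\subsection{Half-differentials}\label{sec:half}

Give $\can$ the Hermitian metric induced by $g$. We write $R^L$ for the curvature of the Chern connection of a Hermitian holomorphic line bundle $L$.

\begin{definition}
The bundle $L$ is \emph{half-canonical} if $R^L=\frac12R^\can$. A holomorphic section of such a bundle is a \emph{half-differential}.
\end{definition}

We do not require $L^2$ to be isomorphic to $\can$. Indeed, \emph{every} holomorphic line bundle of degree $\frac12\deg\can$ has a half-canonical metric. For any metric on it, the form $R^L-\frac12R^\can$ has integral zero, and one removes this form by a conformal change after solving a Poisson equation.

Let $L$ be half-canonical, and let $\nabla$ be the pullback of its Chern connection to $\pi^*L$. We let the three vector fields act on sections of $\pi^*L$ by
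\begin{equation}\label{eqn:twisted}
X:=\nabla_X,\qquad H:=\nabla_H,\qquad V:=\nabla_V+\tfrac i2 .
\end{equation}

\begin{lemma}\label{lem:comm}
The operators \eqref{eqn:twisted} are formally skew-adjoint and satisfy \eqref{eqn:comm}.
\end{lemma}

\begin{proof}
Skew-adjointness holds because $\nabla$ is unitary and the vector fields preserve $\mu$. The curvature of a pullback connection vanishes on vertical vectors. Hence, for any Hermitian holomorphic line bundle $L$,
\begin{gather*}
[\nabla_V,\nabla_X]=\nabla_H,\qquad [\nabla_V,\nabla_H]=-\nabla_X,\\
[\nabla_X,\nabla_H]=K\nabla_V+R^L(v,Jv).
\end{gather*}
For $L=\can$, evaluation on $v$ trivializes $\pi^*\can$. It turns $\nabla_X$, $\nabla_H$, and $\nabla_V+i$ into the vector fields $X$, $H$, and $V$. Comparison with \eqref{eqn:comm} shows that $R^\can(v,Jv)=iK$. For half-canonical $L$ we therefore get $[\nabla_X,\nabla_H]=K(\nabla_V+\frac i2)$.
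\end{proof}

Sections of $\pi^*L$ thus have expansions $u=\sum u_k$ with $Vu_k=iku_k$, where now $k\in\frac12+\Z$. The operators $\eta_\pm$ are defined as before, and \eqref{eqn:modes} still holds. The mode $k=\frac12$ consists of the sections pulled back from $M$. Since $v+iJv$ has type $(0,1)$, such a section $s$ is holomorphic if and only if $\eta_-s=0$.

\begin{lemma}\label{lem:factor}
Let $m\geq1$, and let $q\ne0$ be a holomorphic $m$-differential. There are half-canonical bundles $L_1,\dots,L_{2m}$, holomorphic sections $s_i$ of $L_i$, and a multilinear product
\[
\pi^*L_1\times\dots\times\pi^*L_{2m}\to SM\times\C
\]
such that $s_1\cdots s_{2m}=q$. The operators $X$, $H$, and $V$ obey the Leibniz rule for this product.
\end{lemma}

\begin{proof}
The divisor of $q$ has degree $m\deg\can$, and $\deg\can$ is even. Write it as a sum of $2m$ effective divisors $D_i$, each of degree $\frac12\deg\can$. Let $L_i=\mathcal O(D_i)$ with a half-canonical metric, and let $s_i$ be a section with divisor $D_i$. There is a holomorphic isomorphism $\bigotimes_iL_i\to\can^m$ that takes $\bigotimes_i s_i$ to $q$.

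The two sides have the same curvature. The logarithm of the ratio of their metrics is therefore harmonic, hence constant, and the Chern connections agree. Define the product by following this isomorphism with evaluation on $(v,\dots,v)$. Evaluation turns $\nabla_X$, $\nabla_H$, and $\nabla_V+im$ into $X$, $H$, and $V$. The Leibniz rule follows, since $2m\cdot\frac i2=im$.
\end{proof}

\subsection{The energy inequality}\label{sec:energy}

In this subsection, ``section'' means either a function on $SM$ or a section of $\pi^*L$ with $L$ half-canonical. Put $Q(f)=\|Xf\|^2-(Kf,f)$.

\begin{proposition}\label{prop:energy}
Suppose that $M$ has no conjugate points. Then $Q(f)\geq0$ for every smooth section $f$, and every smooth section $u$ satisfies
\begin{equation}\label{eqn:energy}
\sum_k(k^2-1)\|(Xu)_k\|^2=Q(Vu)\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
The equality is the Pestov identity. It uses only skew-adjointness and \eqref{eqn:comm}, so it applies in both cases. From $XV=VX-H$ and $HV=VH+X$ we get
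\[
XV^2X-VX^2V=VXH-HVX=V[X,H]-X^2=VKV-X^2 .
\]
Pairing with $u$ gives $\|VXu\|^2-\|Xu\|^2=\|XVu\|^2-(KVu,Vu)$, which is the equality in \eqref{eqn:energy}.

To see that $Q\geq0$, write $f$ along the orbit of $v$ as $a(t)$ times a parallel unit section, and put $b(t)=\sin(\pi t/T)\,a(t)$. Since there are no conjugate points, $\int_0^T(|b'|^2-K|b|^2)\,dt\ge0$. Integrating over $v$ and using $\operatorname{Re}(Xf,f)=0$ gives
\[
\frac T2\,Q(f)+\frac{\pi^2}{2T}\|f\|^2\ge0 .
\]
Now divide by $T$ and let $T\to\infty$.
\end{proof}

\begin{corollary}\label{cor:zero}
If $M$ has no conjugate points, $u\in C^\infty(SM)$, and $Xu\in\Omega_0$, then $u$ is constant.
\end{corollary}

\begin{proof}
Here \eqref{eqn:energy} reads $-\|Xu\|^2\ge0$. So $u$ is invariant, and the flow has a dense orbit.
\end{proof}

\section{Invariant distributions}\label{sec:inv}

\subsection{Wavefront sets}

We write $\WF(w)\subset T^*SM\setminus0$ for the wavefront set of a distribution \cite[Chapter 8]{Ho90}. The two lemmas below apply to scalar distributions and to distributional sections of $\pi^*L$. Both are essentially known \cite{Gu17,GLP25,BLP24}. The first is proved in Appendix \ref{sec:appendix}.

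\begin{lemma}\label{lem:fourier}
Let $w$ be a distributional section.
\begin{enumerate}
\item If $w_k=0$ for all $k$ below some $k_0$, then $\sigma(V)\ge0$ for all $\sigma\in\WF(w)$.
\item If $\sigma(V)>0$ for all $\sigma\in\WF(w)$, then every $w_k$ is smooth, $\sup|w_k|$ grows at most polynomially in $k$, and $\sum_{k\le0}w_k$ is smooth.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:wf}
If $Xw=0$ and $w_k=0$ for all $k$ below some $k_0$, then $\WF(w)\subset\cone^+$.
\end{lemma}

\begin{proof}
Let $\sigma\in\WF(w)$. Since $Xw=0$, microlocal ellipticity gives $\sigma(X)=0$. Moreover, $w$ is invariant under the flow, which acts on $\pi^*L$ by parallel transport. Hence $\sigma_t\in\WF(w)$ for all $t$. Lemma \ref{lem:fourier}(1) now gives $j_\sigma(t)\ge0$ for all $t$.
\end{proof}

\subsection{Extending half-differentials}

\begin{proposition}\label{prop:extend}
Suppose that $M$ has no conjugate points, and let $s$ be a holomorphic section of a half-canonical bundle $L$. There is a distributional section
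\[
w=s+w_{5/2}+w_{9/2}+\cdots
\]
of $\pi^*L$ with $Xw=0$. Its modes are smooth, and $\sup|w_k|$ grows at most polynomially.
\end{proposition}

\begin{proof}
Let $\mathcal D$ be the space of smooth sections whose modes lie in $\{\frac32,\frac72,\dots\}$. Let $I=\{\frac52,\frac92,\dots\}$, and let $\mathcal H$ be the Hilbert space of sequences $(f_k)_{k\in I}$, with $f_k$ an $L^2$ section in the $k$th mode, normed by
\[
\|f\|_{\mathcal H}^2=\sum_{k\in I}(k^2-1)\|f_k\|^2 .
\]
For $u\in\mathcal D$, the modes of $Xu$ lie in $\{\frac12\}\cup I$. Put $Ru=((Xu)_k)_{k\in I}\in\mathcal H$. The coefficient of the mode $\frac12$ in \eqref{eqn:energy} is $-\frac34$, so
\begin{equation}\label{eqn:key}
\tfrac34\,\|(Xu)_{1/2}\|^2\le\|Ru\|_{\mathcal H}^2 .
\end{equation}
Hence $Ru\mapsto-((Xu)_{1/2},s)$ is a well-defined bounded linear functional on $R\mathcal D\subset\mathcal H$. By the Riesz representation theorem, there are $L^2$ sections $w_k$ in the modes $k\in I$ such that
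\[
\sum_{k\in I}\frac{\|w_k\|^2}{k^2-1}\le\frac43\|s\|^2
\quad\text{and}\quad
\sum_{k\in I}((Xu)_k,w_k)=-((Xu)_{1/2},s)
\]
for all $u\in\mathcal D$. The first bound shows that $w=s+\sum_{k\in I}w_k$ is a distribution. The identity says that $(Xu,w)=0$ for $u\in\mathcal D$, so $(Xw)_k=0$ for $k=\frac32,\frac72,\dots$. By \eqref{eqn:modes}, the only other mode of $Xw$ that could be nonzero is $(Xw)_{-1/2}=\eta_-s$. This vanishes because $s$ is holomorphic. Thus $Xw=0$.

The last assertion follows from Lemma \ref{lem:wf}, \eqref{eqn:strict}, and Lemma \ref{lem:fourier}(2).
\end{proof}

\subsection{Products}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
We may assume that $q\ne0$. Factor $q=s_1\cdots s_{2m}$ by Lemma \ref{lem:factor}, and let $w^{(i)}$ be the extension of $s_i$ given by Proposition \ref{prop:extend}. For $n\in\Z$ put
\[
w_n=\sum_{k_1+\dots+k_{2m}=n}w^{(1)}_{k_1}\cdots w^{(2m)}_{k_{2m}} .
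\]
Only indices $k_i\ge\frac12$ contribute. So the sum is finite, $w_n=0$ for $n<m$, and $w_m=q$. The Leibniz rule for $V$ shows that $w_n\in\Omega_n$. Since $\sup|w_n|$ grows at most polynomially, $w=\sum_n w_n$ is a distribution. Finally, the Leibniz rule for $\eta_\pm$ gives
\[
\eta_+w_{n-1}+\eta_-w_{n+1}
=\sum_{i=1}^{2m}\ \sum_{k_1+\dots+k_{2m}=n}
w^{(1)}_{k_1}\cdots(Xw^{(i)})_{k_i}\cdots w^{(2m)}_{k_{2m}}=0 .
\]
Hence $Xw=0$.
\end{proof}

\section{Consequences of an orbit equivalence}\label{sec:conseq}

In this section $M_1$ has no conjugate points, the metric on $M_2$ is arbitrary, and $\Phi\colon SM_1\to SM_2$ is a smooth orbit equivalence. The kernel of $\pi_1(SM_i)\to\pi_1(M_i)$ is the center, so $\Phi$ induces an isomorphism of surface groups. By the Dehn--Nielsen theorem and the asphericity of $M_2$, there is a diffeomorphism $\psi\colon M_1\to M_2$ such that
\begin{equation}\label{eqn:homotopy}
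\pi\circ\Phi\ \text{ is homotopic to }\ \psi\circ\pi .
\end{equation}

\subsection{Recovering the time parametrization}

\begin{lemma}\label{lem:normalize}
There are $c>0$ and $u\in C^\infty(SM_1)$ such that $\Phi^*\alpha_2=c\,\alpha_1+du$.
\end{lemma}

\begin{proof}
The two-form $\Phi^*d\alpha_2$ has $X_1$ in its kernel, so it equals $f\,d\alpha_1$ for a smooth function $f$. It is closed, so $X_1f=0$, and $f$ is a constant $c$. Thus $\Phi^*\alpha_2-c\alpha_1$ is closed. The circle bundle $SM_1$ has nonzero Euler number, so $\pi^*$ is an isomorphism on first real cohomology. Hence
\[
\Phi^*\alpha_2=c\,\alpha_1+\pi^*b+du
\]
for some closed one-form $b$ on $M_1$ and some smooth function $u$.

Let $\gamma$ be a closed geodesic in $M_1$, of length $\ell$. Then $\Phi$ takes it to a closed geodesic in $M_2$ of length $c\ell+\int_\gamma b$. The reverse of that geodesic is the image of a closed geodesic $\gamma'$ in $M_1$. By \eqref{eqn:homotopy}, $\gamma'$ is freely homotopic to the reverse of $\gamma$, so it too has length $\ell$. Therefore
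\[
0<c\ell+\int_\gamma b=c\ell-\int_\gamma b .
\]
It follows that $c>0$ and that all periods of $b$ vanish. So $b$ is exact and can be absorbed into $du$.
\end{proof}

After replacing $g_1$ by $c^2g_1$ we may assume that $c=1$. The map $\Phi_0(v)=\phi_2^{-u(v)}(\Phi v)$ then satisfies $\Phi_0^*\alpha_2=\alpha_1$. It is a local diffeomorphism of closed manifolds and is homotopic to $\Phi$, so it is a diffeomorphism. It suffices to prove Theorem \ref{thm:orbit} for $\Phi_0$. We therefore assume from now on that
\begin{equation}\label{eqn:contact}
\Phi^*\alpha_2=\alpha_1 .
\end{equation}
Then $\Phi$ conjugates the flows and preserves the Liouville measure. In particular, $\area(M_1)=\area(M_2)$. The induced map $\Phi_*=(\Phi^{-1})^*$ on covectors sends $\Jac_v$ to $\Jac_{\Phi v}$ and commutes with $\sigma\mapsto\sigma_t$. By \eqref{eqn:wronskian} it preserves $W$.

\subsection{Conjugate points and positive cones}\label{sec:cones}

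The next fact is familiar from \cite{Cr90}. We give a short proof.

\begin{lemma}\label{lem:ncp}
The surface $M_2$ has no conjugate points.
\end{lemma}

\begin{proof}
On each surface, identify $\Jac_v$ with $\C$ by $\sigma\mapsto j_\sigma'(0)+ij_\sigma(0)$. For $\sigma\ne0$, let $\Theta(\sigma,T)$ be the change in the argument of $j_\sigma'+ij_\sigma$ over $[0,T]$. Let $Z(\sigma,T)$ be the number of zeros of $j_\sigma$ in $(0,T]$. The argument crosses multiples of $\pi$ only upward, and it does so exactly at these zeros. Hence $|\Theta-\pi Z|\le\pi$. On $M_1$ we have $Z\le1$, and so $\Theta\le2\pi$.

In these coordinates $\Phi_*$ is a smooth map $A\colon SM_1\to SL_2(\R)$. Let $\omega$ be the closed one-form $d\arg(A\cdot1)$. A lift $\tilde A\colon\R\to\R$ of the action of $A(v)$ on arguments is increasing and commutes with translation by $\pi$. Thus $|\tilde A(\theta)-\theta-\tilde A(0)|<\pi$ for all $\theta$. For $0\neq\sigma\in\Jac_v$ it follows that
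\begin{equation}\label{eqn:zeros}
\pi Z(\Phi_*\sigma,T)\le5\pi+\int_0^T\omega(X_1)(\phi_1^tv)\,dt .
\end{equation}

Suppose that $M_2$ has conjugate points. Then there are $T_0>0$ and a nonempty open set $U\subset SM_2$ such that each geodesic starting in $U$ has a conjugate point at a time in $(0,T_0)$. By Sturm's separation theorem, every solution of the Jacobi equation along such a geodesic vanishes somewhere in $(0,T_0)$. Hence
\[
Z(\Phi_*\sigma,NT_0)\ge\sum_{n=0}^{N-1}\mathbf 1_U(\phi_2^{nT_0}\Phi v).
\]
Combine this with \eqref{eqn:zeros} and integrate over $v$. Stokes's theorem gives $\int\omega(X_1)\,d\mu=\pm\int\omega\wedge d\alpha_1=0$. We obtain $N\mu(U)\le5\mu(SM_1)$ for every $N$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:cones}
For one of the two orientations of $M_2$, we have $\Phi_*\cone_1^+=\cone_2^+$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:ncp}, we can apply Lemma \ref{lem:green} on both surfaces. By compactness, $\Phi_*$ changes norms by a bounded factor. It therefore preserves the divergence of the integrals in Lemma \ref{lem:green}(1), and so $\Phi_*G_v^\pm=G_{\Phi v}^\pm$. Since it also preserves $W$, Lemma \ref{lem:green}(2) shows that it maps $\cone_1^+\cup\cone_1^-$ onto $\cone_2^+\cup\cone_2^-$.

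The fibers of $\cone_i^\pm$ are nonempty and connected, and they are separated by the sign of $\sigma(V)$. Thus each $v$ lies in exactly one of the two sets
\[
E^\pm=\{v\in SM_1:\Phi_*\cone^+_{1,v}=\cone^\pm_{2,\Phi v}\}.
\]
The set $E^\pm$ is the projection of the compact set of unit covectors in $\cone_1^+\cap\Phi_*^{-1}\cone_2^\pm$. So both sets are closed, and one of them is all of $SM_1$. If it is $E^-$, we reverse the orientation of $M_2$.
\end{proof}

We give $M_2$ this orientation from now on.

\subsection{Periods}\label{sec:periods}

Write $H^{1,0}(M)\subset H^1(M;\C)$ for the space of classes of holomorphic one-forms.

\begin{proposition}\label{prop:periods}
The map $\psi$ preserves orientation, and
\[
\psi^*H^{1,0}(M_2)=H^{1,0}(M_1).
\]
The same holds for the lifts of $\psi$ to all finite covers.
\end{proposition}

\begin{proof}
Let $a\ne0$ be a holomorphic one-form on $M_1$. Theorem \ref{thm:inv} gives an invariant distribution $w$ on $SM_1$ with $w_1=a$ and $w_k=0$ for $k<1$. Put $w'=w\circ\Phi^{-1}$. Then $X_2w'=0$, and Lemmas \ref{lem:wf} and \ref{lem:cones} give $\WF(w')\subset\cone_2^+$. By \eqref{eqn:strict} and Lemma \ref{lem:fourier}(2), the function
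\[
y=w'_{-1}+w'_{-3}+w'_{-5}+\cdots
\]
is smooth. From \eqref{eqn:modes} and $X_2w'=0$ we get $X_2y=\eta_+w'_{-1}\in\Omega_0$. By Corollary \ref{cor:zero}, $y$ is constant, and it has no zeroth mode, so $y=0$. In particular $w'_{-1}=0$, and $\eta_-w_1'=-\eta_+w'_{-1}=0$. Thus $a':=w_1'$ is a holomorphic one-form on $M_2$.

Let $\beta$ be a closed one-form on $M_2$. By \eqref{eqn:homotopy}, there is a smooth function $f$ such that $\Phi^*\pi^*\beta=\pi^*\psi^*\beta+df$. Evaluating on $X_1$ gives
\[
\beta(\Phi v)=(\psi^*\beta)(v)+X_1f(v).
\]
Now pair with $w$. The last term contributes nothing, since $X_1w=0$. As $\Phi$ preserves the Liouville measure, we obtain
\[
\int_{SM_2}w'\,\beta\,d\mu=\int_{SM_1}w\,\psi^*\beta\,d\mu .
\]
One-forms have only the modes $\pm1$, and $w_{-1}$ and $w'_{-1}$ both vanish. By \eqref{eqn:pairing}, the last identity becomes
\[
\int_{M_2}a'\wedge\beta=\int_{M_1}a\wedge\psi^*\beta .
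\]
If $\varepsilon=\pm1$ is the degree of $\psi$, then Poincar\'e duality gives $\psi^*[a']=\varepsilon[a]$. Hence
\[
0\le i\int_{M_2}a'\wedge\overline{a'}=\varepsilon\, i\int_{M_1}a\wedge\overline a ,
\]
which forces $\varepsilon=1$. We have shown that $H^{1,0}(M_1)\subset\psi^*H^{1,0}(M_2)$, and the two spaces have the same dimension.

For a finite cover, lift $\Phi$, $\psi$, and the homotopy \eqref{eqn:homotopy}. The absence of conjugate points, the identity \eqref{eqn:contact}, and the conclusion of Lemma \ref{lem:cones} all pass to the cover, so the same proof applies.
\end{proof}

\section{Completion of the proofs}\label{sec:completion}

\subsection{The conformal structure}

The idea of combining Torelli's theorem with finite covers comes from \cite{GLP25}. We prove the following version in Appendix \ref{sec:appendix}.

\begin{lemma}\label{lem:torelli}
Let $\psi\colon M_1\to M_2$ be an orientation-preserving diffeomorphism of compact Riemann surfaces of genus at least $2$. If the lift of $\psi$ to every finite regular cover preserves $H^{1,0}$, then $\psi$ is homotopic to a biholomorphism.
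\end{lemma}

\subsection{The metric}\label{sec:isometry}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
Suppose first that both surfaces are orientable and of genus at least $2$, and normalize as in \eqref{eqn:contact}. Proposition \ref{prop:periods} and Lemma \ref{lem:torelli} give a biholomorphism $F$ homotopic to $\psi$. Write $F^*g_2=n^2g_1$ with $n>0$. By \eqref{eqn:homotopy} and compactness, $\Phi$ and $F$ have lifts $\widetilde\Phi\colon S\widetilde M_1\to S\widetilde M_2$ and $\widetilde F\colon\widetilde M_1\to\widetilde M_2$ such that, for some $C$,
\begin{equation}\label{eqn:bounded}
d\big(\pi\widetilde\Phi v,\widetilde F\pi v\big)\le C\quad\text{for all }v\in S\widetilde M_1 .
\end{equation}

We now use Katok's argument \cite{Ka88}. Geodesics in $\widetilde M_2$ minimize length, so for $T>0$ we have
\[
T=d\big(\pi\widetilde\Phi v,\pi\widetilde\Phi\phi_1^Tv\big)\le2C+\int_0^Tn(\pi\phi_1^tv)\,dt .
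\]
Integrating over $SM_1$ and letting $T\to\infty$ gives $\int_{M_1}n\ge\area(M_1)$. On the other hand, $\int_{M_1}n^2=\area(M_2)=\area(M_1)$. Hence $\int_{M_1}(n-1)^2\le0$, and $F$ is an isometry.

The map $\Psi=dF^{-1}\circ\Phi$ commutes with $\phi_1^t$. By \eqref{eqn:bounded}, its lift takes each geodesic to one at bounded distance from it. Let $v_0$ be an expansive vector with dense orbit, as provided by Theorem \ref{thm:CKW}. Then $\Psi v_0=\phi_1^{t_0}v_0$ for some $t_0$. So $\Psi=\phi_1^{t_0}$ on the orbit of $v_0$, and by continuity everywhere. Thus $\Phi=\phi_2^{t_0}\circ dF$. Undoing the normalization gives the formula in the theorem.

Finally, let $M_1$ and $M_2$ be as in the statement. The group $\pi_1(SM_2)\cong\pi_1(SM_1)$ is not virtually abelian, so $M_2$ also has negative Euler characteristic. For such a surface, the fiber generates the largest cyclic normal subgroup of $\pi_1(SM)$, and the centralizer of this subgroup corresponds to the orientable cover. Thus either both surfaces are orientable, or neither is.

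In the second case, $\Phi$ lifts to the orientation double covers, and the lift intertwines the deck involutions $d\iota_1$ and $d\iota_2$. The case already proved gives a homothety $\hat F$ and a function $\hat\tau$ on the covers. Then $\hat F^{-1}\iota_2\hat F\iota_1$ is an isometry homotopic to the identity, so it is the identity. Therefore $\hat F$ descends. The function $\hat\tau\circ d\iota_1-\hat\tau$ vanishes on every nonclosed orbit, and in particular on a dense one. So $\hat\tau$ descends as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
Apply Theorem \ref{thm:orbit}. Since $\Phi$ preserves time, we have $c+X_1\tau=1$. Integrating over $SM_1$ gives $c=1$. Then $\tau$ is invariant, and hence constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:symp}]
A symplectomorphism preserves the oriented characteristic foliation of the boundary, which is the orbit foliation of the geodesic flow. By Theorem \ref{thm:orbit} the surfaces are homothetic. The symplectic volume of the disk bundle is $\pi\area(M_i)$, so the ratio of the homothety is $1$.
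\end{proof}

\subsection{The cohomological equation}

\begin{proof}[Proof of Theorem \ref{thm:tomo}]
We prove the following claim by induction on $n\ge0$:
\begin{equation}\label{eqn:claim}
\text{if $u$ is smooth, $u_k=0$ for $k\le n$, and $Xu\in\Omega_n$, then $u=0$.}
\end{equation}
For $n=0$ this follows from Corollary \ref{cor:zero}.

For $n=1$, put $f=Vu$. Then \eqref{eqn:energy} gives $Q(f)=0$. Since $Q$ is nonnegative, $f$ lies in its kernel, so $X^2f+Kf=0$. Along any orbit, the real and imaginary parts of $f$ therefore solve the Jacobi equation, and they are bounded together with their derivatives. By Lemma \ref{lem:green}(1), both belong to the line $G^+$. Applying this to a dense orbit shows that $f$ is a constant multiple of a real function. But $f$ has only positive modes, so $f=0$, and hence $u=0$.

Now let $n\ge2$. Given a holomorphic $n$-differential $q$, let $w$ be its extension from Theorem \ref{thm:inv}. Then $(Xu,q)=(Xu,w)=0$. So $Xu$ is orthogonal to the kernel of $\eta_-$ on $\Omega_n$, and ellipticity gives $y\in\Omega_{n-1}$ with $Xu=\eta_+y$. We have $X(u-y)=-\eta_-y\in\Omega_{n-2}$. By induction $u=y$. These two functions have no modes in common, so $u=0$. This proves \eqref{eqn:claim}.

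Let $u$ be as in the theorem. For $n=m-1$ and $n=m$, the function $u_{n+1}+u_{n+3}+\cdots$ satisfies the hypotheses of \eqref{eqn:claim}, by \eqref{eqn:modes}. Thus $u_k=0$ for $k\ge m$. The same argument applied to $\overline u$ deals with $k\le-m$.

The statement about tensors follows by keeping the modes of one parity. Indeed, symmetric $m$-tensors are the functions with modes in $\{-m,-m+2,\dots,m\}$, and $X$ acts on them as the symmetrized covariant derivative.
\end{proof}

\appendix
\section{Proofs of auxiliary results}\label{sec:appendix}

\begin{proof}[Proof of Lemma \ref{lem:green}]
Let $a,b$ be the solutions of the Jacobi equation with $a(0)=b'(0)=1$ and $a'(0)=b(0)=0$. Since $b$ vanishes only at $0$, the function $r=a/b$ is defined on $\R\setminus\{0\}$, and $r'=-b^{-2}$. It maps $(0,\infty)$ onto an interval $(r_+,\infty)$, and $(-\infty,0)$ onto an interval $(-\infty,r_-)$.

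The solution $a-cb$ vanishes at $t$ exactly when $r(t)=c$. No nonzero solution has two zeros, so the two intervals are disjoint. Thus $r_\pm$ are finite and $r_-\le r_+$. Moreover, $\cone_v^+$ consists of the positive multiples of the solutions $a-cb$ with $c\in[r_-,r_+]$. In particular it is nonempty and convex.

Choose $\kappa>0$ with $K\ge-\kappa^2$. If a solution $j$ has no zero in $[t-1,t+1]$, then comparison for the Riccati equation gives $|j'(t)/j(t)|\le\kappa\coth\kappa$. So for every nonzero $\sigma$, the quantities $|\sigma_t|$ and $|j_\sigma(t)|$ are comparable when $|t|$ is large.

For $j=a-cb$ and large $|t|$ we have
\[
j^{-2}=(b/j)'=\Big(\frac1{r-c}\Big)' .
\]
Hence the integral of $j^{-2}$ diverges at $\pm\infty$ if and only if $c=r_\pm$. The integral of $b^{-2}=-r'$ converges at both ends. This proves (1), with $G_v^\pm$ spanned by $a-r_\pm b$. Part (2) follows from the description of $\cone_v^+$ and the identity $W(a-r_+b,a-r_-b)=r_+-r_-\ge0$.
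\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fourier}]
Work over a coordinate disk $U\subset M$, trivialize $L$ over $U$, and write $SU=U\times S^1$ with fiber angle $\theta$. If $\sigma=\xi\cdot dx+\lambda\,d\theta$, then $\sigma(V)=\lambda$. Fix $\chi\in C_c^\infty(U)$, and let $\hat w(\xi,l)$ be the Fourier transform of $\chi w$, where $(\xi,l)\in\R^2\times\Z$. It is polynomially bounded. The mode $k$ corresponds to $l=k$ for functions, and to $l=k-\frac12$ for sections of $\pi^*L$.

(1) Let $\rho(\theta)$ be a smooth cutoff supported in a short arc. Up to a constant, the Fourier transform of $\rho\chi w$ at $(\xi,\lambda)\in\R^2\times\R$ is $\sum_l\hat w(\xi,l)\hat\rho(\lambda-l)$. Here $l$ is bounded below. So for $\lambda<0$ and every $N$ we have $|\hat\rho(\lambda-l)|\le C_N(1+|\lambda|+|l|)^{-N}$. The sum therefore decreases rapidly in each cone $\lambda\le-\epsilon|\xi|$, which proves (1).

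(2) The wavefront set is closed, so there is $\epsilon>0$ such that $\WF(\chi w)$ misses the closed cone $\lambda\le\epsilon|\xi|$. By \cite[Proposition 8.1.3]{Ho90} and a partition of unity in $\theta$, the function $\hat w$ decreases rapidly in the region $l\le\epsilon|\xi|$. This region contains all points with $l\le0$, so $\chi\sum_{k\le0}w_k$ is smooth. For fixed $l$ it contains all $\xi$ with $|\xi|\ge|l|/\epsilon$. Hence each $\chi w_k$ is smooth, and
\[
\sup|\chi w_k|\le C\int_{\R^2}|\hat w(\xi,l)|\,d\xi
\]
is bounded by a polynomial in $|l|$. A partition of unity on $M$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:torelli}]
We use the following classical facts about compact Riemann surfaces of genus at least $2$.
\begin{enumerate}[label=(\alph*)]
\item An isomorphism of first integral homology groups that preserves the intersection form and $H^{1,0}$ equals $\pm F_*$ for some biholomorphism $F$. This is Torelli's theorem \cite[Theorem 12.1]{Mi86}.
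\item The group of conformal automorphisms is finite and acts faithfully on first homology \cite[Chapter V]{FK92}.
\item Two elements of the fundamental group that are conjugate in every finite quotient are conjugate \cite{St72}. An automorphism of this group that preserves every conjugacy class is inner \cite{Gro74}.
\end{enumerate}

Use $\psi$ to identify both fundamental groups with a group $\Gamma$. Let $N\subset\Gamma$ be normal and of finite index, let $M_i^N$ be the associated covers, and let $\psi^N\colon M_1^N\to M_2^N$ be a $\Gamma/N$-equivariant lift of $\psi$. By (a), there is a biholomorphism $F^N\colon M_1^N\to M_2^N$ with $F^N_*=\pm\psi^N_*$.

For $\gamma\in\Gamma/N$, the automorphisms $F^N\gamma(F^N)^{-1}$ and $\gamma$ of $M_2^N$ have the same action on homology. By (b) they are equal. So $F^N$ is equivariant, and it covers a biholomorphism $F_N\colon M_1\to M_2$. The map $\psi^{-1}F_N$ has a lift to $M_1^N$ that commutes with $\Gamma/N$. Therefore every loop in $M_1$ and its image under $\psi^{-1}F_N$ define conjugate elements of $\Gamma/N$.

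Now let $N_j$ be the intersection of all subgroups of index at most $j$. By (b), a single biholomorphism $F$ occurs as $F_{N_j}$ for infinitely many $j$. Every finite quotient of $\Gamma$ factors through $\Gamma/N_j$ for all large $j$. By (c), the map $\psi^{-1}F$ preserves every conjugacy class in $\Gamma$, and so induces an inner automorphism. Since $M_1$ is aspherical, $\psi^{-1}F$ is homotopic to the identity.
\end{proof}

\begin{thebibliography}{CKW22}

\bibitem[BBB87]{BBB87} W.~Ballmann, M.~Brin, and K.~Burns, \emph{On surfaces with no conjugate points}, J. Differential Geom. \textbf{25} (1987), 249--273.

\bibitem[BK85]{BK85} K.~Burns and A.~Katok, \emph{Manifolds with non-positive curvature}, Ergodic Theory Dynam. Systems \textbf{5} (1985), 307--317.

\bibitem[BLP24]{BLP24} J.~Bohr, T.~Lefeuvre, and G.~P. Paternain, \emph{Invariant distributions and the transport twistor space of closed surfaces}, J. Lond. Math. Soc. (2) \textbf{109} (2024).

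\bibitem[CFF92]{CFF92} C.~Croke, A.~Fathi, and J.~Feldman, \emph{The marked length-spectrum of a surface of nonpositive curvature}, Topology \textbf{31} (1992), 847--855.

\bibitem[CK94]{CK94} C.~Croke and B.~Kleiner, \emph{Conjugacy and rigidity for manifolds with a parallel vector field}, J. Differential Geom. \textbf{39} (1994), 659--680.

\bibitem[CKW21]{CKW21} V.~Climenhaga, G.~Knieper, and K.~War, \emph{Uniqueness of the measure of maximal entropy for geodesic flows on certain manifolds without conjugate points}, Adv. Math. \textbf{376} (2021), 107452.

\bibitem[CKW22]{CKW22} V.~Climenhaga, G.~Knieper, and K.~War, \emph{Closed geodesics on surfaces without conjugate points}, Commun. Contemp. Math. \textbf{24} (2022); arXiv:2008.02249.

\bibitem[Cr90]{Cr90} C.~Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. \textbf{65} (1990), 150--169.

\bibitem[Cr04]{Cr04} C.~Croke, \emph{Rigidity theorems in Riemannian geometry}, Geometric methods in inverse problems and PDE control, IMA Vol. Math. Appl. 137, Springer, 2004, 47--72.

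\bibitem[DS03]{DS03} N.~Dairbekov and V.~Sharafutdinov, \emph{Some problems of integral geometry on Anosov manifolds}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 59--74.

\bibitem[FK92]{FK92} H.~Farkas and I.~Kra, \emph{Riemann surfaces}, 2nd ed., Springer, 1992.

\bibitem[GK80]{GK80} V.~Guillemin and D.~Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology \textbf{19} (1980), 301--312.

\bibitem[GLP25]{GLP25} C.~Guillarmou, T.~Lefeuvre, and G.~P. Paternain, \emph{Marked length spectrum rigidity for Anosov surfaces}, Duke Math. J. \textbf{174} (2025).

\bibitem[Gr58]{Gr58} L.~W. Green, \emph{A theorem of E. Hopf}, Michigan Math. J. \textbf{5} (1958), 31--34.

\bibitem[Gro74]{Gro74} E.~Grossman, \emph{On the residual finiteness of certain mapping class groups}, J. London Math. Soc. (2) \textbf{9} (1974), 160--164.

\bibitem[Gu17]{Gu17} C.~Guillarmou, \emph{Invariant distributions and X-ray transform for Anosov flows}, J. Differential Geom. \textbf{105} (2017), 177--208.

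\bibitem[H\"o90]{Ho90} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem[Ka88]{Ka88} A.~Katok, \emph{Four applications of conformal equivalence to geometry and dynamics}, Ergodic Theory Dynam. Systems \textbf{8$^*$} (1988), 139--152.

\bibitem[Le26]{Le26} T.~Lefeuvre, \emph{On the singular set of the geodesic flow on nonpositively curved surfaces}, arXiv:2610.16612.

\bibitem[Mi86]{Mi86} J.~S. Milne, \emph{Jacobian varieties}, Arithmetic geometry, Springer, 1986, 167--212.

\bibitem[Ot90]{Ot90} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. (2) \textbf{131} (1990), 151--162.

\bibitem[PSU14]{PSU14} G.~P. Paternain, M.~Salo, and G.~Uhlmann, \emph{Spectral rigidity and invariant distributions on Anosov surfaces}, J. Differential Geom. \textbf{98} (2014), 147--181.

\bibitem[PU05]{PU05} L.~Pestov and G.~Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. (2) \textbf{161} (2005), 1093--1110.

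\bibitem[RRW26]{RRW26} F.~Rodriguez Hertz, J.~Rodriguez Hertz, and W.~Wu, \emph{Ergodicity of the geodesic flow on nonpositively curved surfaces}, arXiv:2610.27697.

\bibitem[St72]{St72} P.~F. Stebe, \emph{Conjugacy separability of certain Fuchsian groups}, Trans. Amer. Math. Soc. \textbf{163} (1972), 173--188.

\end{thebibliography}

\end{document}
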